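\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\O}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
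\newcommand{\hO}{\widehat\Omega}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Zer}{Zeros}

\title{Cycles on zero loci and a uniform Noether--Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the zero locus of a general section of a vector bundle on a smooth projective variety $Y$, where the bundle has been twisted by degrees at least $d\gg0$. We prove that every positive-dimensional subvariety of $X$ of degree at most $\epsilon d^2\deg X$ is rationally equivalent to the restriction of an integral cycle on $Y$. The main step is a Noether--Lefschetz theorem which holds at once for all subvarieties of $Y$ defined in degree $\epsilon d$. As an application, we compute the minimal degree and the covering degree of curves on $X$, solving a problem of Chen--Church--Zhao.
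\end{abstract}
\maketitle

\section{Introduction}

A subvariety $X$ of a projective variety $Y$ inherits algebraic cycles from $Y$ by intersection. When $X$ is general and sufficiently positive, one expects that in positive dimension it has no others, up to rational equivalence. For divisors this is the content of the Lefschetz theorems. We prove it in every codimension, with integer coefficients, for subvarieties whose degree is not too large.

Throughout, $Y\subseteq\P^N$ is a smooth complex projective variety of dimension $\nu$ with hyperplane class $H$. We fix vector bundles $E_1,\dots,E_q$ on $Y$ of ranks $r_1,\dots,r_q\geq 1$, with $r=\sum r_i<\nu$. For integers $d=d_1\le\dots\le d_q$ we put
\[ E=E_1(d_1)\oplus\dots\oplus E_q(d_q), \]
and $X\subseteq Y$ is the zero locus of a section $s\in H^0(Y,E)$. Taking every $E_i=\O_Y$ gives the complete intersections of multidegree $(d_1,\dots,d_r)$. In the three theorems below, $d$ is sufficiently large and $\epsilon>0$ is sufficiently small, in terms of $Y\subseteq \P^N$ and the $E_i$ only.

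\subsection*{Chow groups}

\begin{Lthm}\label{A}
Let $s$ be general, and let $Z\subseteq X$ be a subvariety of dimension $k\ge1$ with
\[ \deg Z\ \le\ \epsilon\, d^2\deg X. \]
Then there is a $(k+r)$-cycle $W$ on $Y$, with integer coefficients, such that $[Z]=W|_X$ in $\CH_k(X)$. In particular, if $Y=\P^N$, then $Z$ is rationally equivalent to an integer multiple of a linear section of $X$.
\end{Lthm}

Here ``general'' refers to a Zariski open set of sections. The theorem therefore applies to most complete intersections of a given large multidegree defined over $\Q$.

The problem goes back to Griffiths and Harris \cite{GH85}, who made five conjectures of increasing strength about curves on a very general hypersurface of degree $d\geq 6$ in $\P^4$. The last one says that every smooth curve is cut out by a surface, and was disproved by Voisin \cite{Voi89}. The other four together say that $\CH_1(X)$ is generated by a plane section. Green \cite{Gre89} and Voisin showed that the image of the Abel--Jacobi map is torsion. Nori extended this to his connectivity theorem, and conjectured that $\CH^p(Y)_\Q\to\CH^p(X)_\Q$ is bijective for $p<\dim X$ when $X$ is a very general complete intersection of large multidegree \cite[Conjecture 7.2.5]{Nor93}. These cohomological theorems do not produce rational equivalences.

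Subvarieties of very small degree are better understood. Chen, Church and Zhao \cite{CCZ24} proved that $\deg Z\geq \deg X$ on a general complete intersection of large multidegree. Generalizing work of Wu \cite{Wu90}, Chen and Yang \cite{CY25} showed that on a general hypersurface, a subvariety of degree at most $b\deg X$ is cut out by a subvariety of $\P^N$ once $d$ is large in terms of $b$ and $N$. In another direction, Ravindra \cite{Rav09} treated arithmetically Gorenstein curves.

Theorem~\ref{A} is the surjectivity statement of these conjectures, in integral form, for $\deg Z\le\epsilon d^2\deg X$. We do not prove the conjectures in full: the degree bound is essential to our method, as we explain in \S\ref{sec:compl}.

\subsection*{Noether--Lefschetz for all subvarieties of low degree}

For a fixed normal threefold $\Sigma$ and a very general hypersurface $X$ of large degree, every divisor class on $\Sigma\cap X$ comes from $\Sigma$; see Ravindra--Srinivas \cite{RS09}, and \cite{RS06} for higher dimensions. Our second result reverses the order of the quantifiers.

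\begin{Lthm}\label{B}
Let $s$ be very general and let $k\geq1$. Let $\Sigma\subseteq Y$ be any closed subset of dimension at most $k+r+1$ which is cut out by forms of degree at most $\epsilon d$. Then the Gysin map
\[ \CH_{k+r}(\Sigma)\longrightarrow\CH_k(\Sigma\cap X) \]
is surjective.
\end{Lthm}

The set $\Sigma$ is chosen after $X$. It may be reducible, arbitrarily singular, and tangent to $X$. There is also no bound on the degrees of the cycles. For instance, on a very general hypersurface of degree $d$ in $\P^4$, every curve lying on a hypersurface of degree at most $\epsilon d$ is rationally equivalent to a multiple of a plane section. The linear order of the bound $\epsilon d$ is optimal (Example~\ref{ex:sharp}).

Theorem~\ref{B} does not follow from a count of parameters. Hypersurfaces of degree $\epsilon d$ in $\P^4$ depend on roughly $d^4$ parameters, while Noether--Lefschetz loci can have codimension linear in $d$ (see \cite{Otw03} and the references there).

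\subsection*{Minimal degrees of curves}

The \emph{covering degree} of $X$ is the least degree of a family of curves which covers $X$. Problem 6.4 of \cite{CCZ24} asks whether the zero locus of a general section of $E_1(d)$ has covering degree at least of order $d^r$. We determine it exactly.

\begin{Lthm}\label{C}
Let $s$ be general. Every subvariety $Z\subseteq X$ of dimension $k\ge1$ and degree at most $\epsilon d\deg X$ is a generically transverse intersection $X\cap V$, for a subvariety $V\subseteq Y$ of dimension $k+r$. The least degree of a curve on $X$ equals
\[ \min\{\,c_r(E)\cdot H\cdot V\ \mid\ V\subseteq Y,\ \dim V=r+1\,\}, \]
and the covering degree of $X$ is the same minimum taken over those $V$ which move in a family covering $Y$. Both numbers are of order $d_1^{r_1}\cdots d_q^{r_q}$.
\end{Lthm}

\subsection*{Method and plan of the paper}

A subvariety $V$ of low degree which depends on $X$ can be differentiated with respect to the coefficients of $s$. We do this along vector fields with poles of low order on the universal zero locus, a tool developed by Clemens, Ein, Voisin and Siu \cite{Cle86,Ein88,Voi96,Siu04}. In \S\ref{sec:frames} this gives a Jacobian determinant $J$ of low degree, away from which $V$ is smooth and transverse to $X$.

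In \S\ref{sec:lef} we show that perturbing $s$ by a small multiple of $J^2$ does not change the topology of $(V\cap X)\setminus\{J=0\}$. Hence the Lefschetz theorem for general sections applies to it. When $V\cap X$ is a surface, we must also show that the class of a curve on it comes from $V$. This is done in \S\ref{sec:NL}: the associated line bundle has a connection with only $J$ in the denominator, and the curvature has such low degree that it extends to a closed form on $V$. As in \cite{Nor93,Jos95}, the required vanishing comes from using differential forms on the total space of the family. The three theorems are proved in \S\ref{sec:proofs}, and \S\ref{sec:compl} discusses the limits of the method.

\subsection*{Conventions}

Varieties are integral. A \emph{form} of degree $m$ is the restriction to $Y$ of a homogeneous polynomial. A closed subset of $Y$ is \emph{defined in degree $m$} if it is the common zero set of forms of degree $m\geq 1$; it is then defined in every larger degree. For a subvariety $Z$, we write $\Sigma_m(Z)$ for the common zero set of the forms of degree $m$ vanishing on $Z$. Except in the proof of Proposition~\ref{prop:lef}, constants depend only on $Y\subseteq\P^N$ and the $E_i$.

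\section{Vector fields and frames}\label{sec:frames}

\subsection{The generic zero locus}

Until the end of \S\ref{sec:NL} we work in the following setting.

\begin{situation}\label{sit}
Let $B=H^0(Y,E)$, with basis $e_\alpha$ and dual coordinates $t_\alpha$. Let $K$ be an algebraically closed extension of $\C(B)$ of finite transcendence degree. We extend scalars to $K$ without changing notation, and take $s=\sum t_\alpha e_\alpha$. Its zero locus $X$ is smooth of codimension $r$. Extend each $\partial/\partial t_\alpha$ to a derivation of $K$, and for $g=\sum g_\alpha e_\alpha\in B$ put $D_g=\sum g_\alpha\,\partial/\partial t_\alpha$. Thus $D_gs=g$.
\end{situation}

For a subscheme $W\subseteq Y$, let $\wh W$ be its punctured affine cone. Let $\hO^p_W$ be the sheaf on $W$ of K\"ahler $p$-forms on $\wh W$ \emph{relative to $\C$} which are homogeneous of degree $0$. Then $\hO_W^p(\ell)$ is the sheaf of $p$-forms of degree $\ell$, and the exterior derivative preserves degrees. If $W$ is smooth, then $\hO^1_W$ is locally free with determinant $\omega_W$, once a basis of $\Omega_{K/\C}$ is fixed. The bundle $\hO^1_Y$ is the direct sum of a fixed bundle defined over $\C$ and the trivial bundle $\Omega_{K/\C}\otimes\O_Y$.

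Let $\cD$ be the bundle on $Y$ whose local sections are tuples $\nabla=(v;\nabla_1,\dots,\nabla_q)$ of the following kind: $v$ is a $K$-linear vector field of degree $0$ on $\wh Y$, and $\nabla_i$ is an operator of degree $0$ on the pullback of $E_i$ satisfying $\nabla_i(fe)=v(f)e+f\nabla_ie$. Locally every $v$ occurs. This bundle does not depend on the $d_i$, and it acts on sections of $E$.

We fix an integer $a\geq1$ which is large enough for the following to hold.
\begin{enumerate}[(a)]
\item The bundles $\omega_Y^{-1}(a)$, $\cD(a)$ and $E_i(a)$ are globally generated. Each $E_i$ is $a$-regular as a sheaf on $\P^N$, and every section of $\O_Y(\ell)$ with $\ell\ge a$ is a form.
\item Given finitely many points of $Y$, some form $\varphi$ of degree $a$ is nonzero at all of them and has the property that, over $\{\varphi\neq0\}$, each $E_i(a)$ has a basis of global sections.
\item For $\cA,\cB$ in a certain finite list of bundles and for $u,v\geq a$, we have $H^i(\cA(u))=0$ for $i>0$ and $H^i(\cA(-u))=0$ for $i<\nu$, and the map
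\[ H^0(\cA(u))\otimes H^0(\cB(v))\longrightarrow H^0(\cA\otimes\cB(u+v)) \]
is surjective.
\end{enumerate}
For (b), take $\varphi$ divisible by a general linear form and by the determinants of general sections of fixed globally generated twists of the $E_i$. The list in (c) consists of the tensor constructions whose twists occur in the proof of Lemma~\ref{lem:coh}. It depends only on $Y\subseteq \P^N$ and the $E_i$. We assume $d\geq a$.

Define $\cT$ by the exact sequence
\begin{equation}\label{eq:T}
0\longrightarrow\cT\longrightarrow\cD\oplus(B\otimes\O_Y)\longrightarrow E\longrightarrow0,\qquad(\nabla,g)\longmapsto\nabla s+g.
\end{equation}
A pair $(\nabla,g)$ determines the $\C$-linear vector field $v+D_g$ on $\wh Y$. If the pair lies in $\cT$, this vector field preserves the ideal generated by the local components of $s$, so it is tangent to $\wh X$.

\begin{lemma}\label{lem:gg}
The bundle $\cT(a)$ is globally generated.
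\end{lemma}

\begin{proof}
The bundle $\cT$ is an extension of $\cD$ by $M=\ker(B\otimes\O_Y\to E)$. By regularity, the module $\bigoplus_{u\geq0}H^0(E(u))$ is generated by $B$ with linear relations. Hence $M(1)$ is globally generated, and $B\otimes H^0(\O_Y(a))\to H^0(E(a))$ is onto. The second fact shows that every global section of $\cD(a)$ lifts to $\cT(a)$.
\end{proof}

\subsection{Frames}

\begin{defn}\label{def:frame}
Let $G=(G_1,\dots,G_c)$ be forms of degree $m$, where $c\geq0$, and let $\Theta$ be a global section of $(\bigwedge^c\cT)((c+1)a)$. Put $dG=dG_1\wedge\dots\wedge dG_c$. The contraction
\[ J=\iota_\Theta\, dG \]
is a form of degree $j=cm+(c+1)a$. We call $(G,\Theta)$ a \emph{frame} if $5j+a\le d$ and each $E_i(a)$ has a basis of global sections over $\{J\neq0\}$. We then write
\[ V^\circ=\{G=0,\ J\neq0\},\qquad S^\circ=V^\circ\cap X. \]
\end{defn}

Where $J\ne0$, the $dG_b$ are independent both in $\hO^1_Y$ and in $\hO^1_X$. So the schemes $V^\circ$ and $S^\circ$ are regular, hence smooth over $K$, and they have pure codimension $c$ in $Y$ and $X$ respectively.

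Let $\fa\subseteq \O_Y$ be an ideal sheaf and $V$ a component of its zero set. By the \emph{threshold} of $V$ we mean the log canonical threshold of $\fa$ at the generic point of $V$, taken to be $0$ if $\fa=0$.

\begin{proposition}\label{prop:frames}
There is an integer constant $\kappa\geq 1$ with the following property. Let $\fa$ be generated by forms of degree $m_0$, where $6\kappa m_0\le d$. Let $V_1,\dots,V_u$ be components of $\Zer(\fa)$ with the same dimension $\delta\geq1$ and the same threshold $t$. Then there are a closed subset $\Sigma^\flat\subseteq\Zer(\fa)$ and a frame with $c=\nu-\delta$ and $j\le\kappa m_0$ such that:
\begin{enumerate}[\normalfont(i)]
\item $\Sigma^\flat$ contains every $V_i$, and contains no component of $\Zer(\fa)$ of threshold larger than $t$;
\item $\Sigma^\flat\cap\{J=0\}$ is defined in degree $\kappa m_0$;
\item each $V_i\setminus\{J=0\}$ is nonempty and is a connected component of $V^\circ$;
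\item $\dim\{G=0\}\le\dim\Zer(\fa)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\fa=0$, take $\Sigma^\flat=Y$, $c=0$ and $\Theta=\varphi$ as in (b). Otherwise let $\fb=\mathcal J(\fa^t)$ be the multiplier ideal, and put $\Sigma^\flat=\Zer(\fb)$. This gives (i). A multiplier ideal taken at the log canonical threshold is radical, so $\fb$ is the maximal ideal at the generic point of each $V_i$.

Since $t\le\nu$, Nadel vanishing and Castelnuovo--Mumford regularity \cite[\S9.4]{Laz04} show that $\fb(m)$ is globally generated for $m=\nu m_0+\nu+1+a$. Let $G_1,\dots,G_c$ be general sections of $\fb(m)$. They satisfy (iv), and they generate the maximal ideal at the generic point of each $V_i$. Choose $\kappa$ so that $\nu m+(\nu+1)a\le\kappa m_0$ for all $m_0\geq1$. Then $j\le\kappa m_0$ and $5j+a\le d$.

We claim that the map $\cT\to\O_Y(m)^c$ given by differentiating the $G_b$ has rank $c$ at the generic point of $V_i$. Suppose not. Let $\Gamma$ be the normalization of a curve in $V_i$ through a general point, and let $e=H\cdot\Gamma$. Pull everything back to $\Gamma$, and let
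\[ Q'\subseteq Q\subseteq\O_\Gamma(m)^c \]
be the images of $\cT$ and of $\cD\oplus(B\otimes\O_Y)$. The sheaf $Q$ has rank $c$, so $\deg Q\le cme$. The sheaf $Q'$ has rank at most $c-1$, so $\deg Q'\geq-(c-1)ae$ by Lemma~\ref{lem:gg}. By \eqref{eq:T}, $Q/Q'$ is a quotient of $E|_\Gamma$ of positive rank. Since $E(a-d)$ is globally generated, $\deg Q/Q'\geq(d-a)e$. Together these give $d\le c(m+a)<j$, a contradiction.

By the claim and Lemma~\ref{lem:gg}, for a general section $\Theta'$ of $(\bigwedge^c\cT)(ca)$ the form $\iota_{\Theta'}dG$ vanishes identically on no $V_i$. Put $\Theta=\varphi\Theta'$, with $\varphi$ as in (b) and nonzero on every $V_i$. This is a frame, and (ii) and (iii) follow.
\end{proof}

\subsection{Proper intersections}

A first consequence is that a set defined in low degree has no excess intersection with $X$ in positive dimension.

\begin{proposition}\label{prop:proper}
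Let $Z\subseteq X$ be a subvariety of dimension $k\geq1$, and suppose $6\kappa^{\nu}m\le d$. Then $\Sigma_m(Z)$ has a component which contains $Z$ and has dimension at least $k+r$. In particular, a closed set of dimension less than $k+r$ defined in degree $m$ contains no $k$-dimensional subvariety of $X$.
\end{proposition}

\begin{proof}
For $0\le i\le\nu$, let $\delta_i$ be the largest dimension of a component of $\Sigma_{\kappa^im}(Z)$ containing $Z$. These numbers do not increase with $i$ and lie between $1$ and $\nu$. So $\delta_i=\delta_{i+1}$ for some $i<\nu$, and the sets $\Sigma_{\kappa^im}(Z)$ and $\Sigma_{\kappa^{i+1}m}(Z)$ have a common component $V\supseteq Z$.

Proposition~\ref{prop:frames} gives a frame with $j\le\kappa^{i+1}m$ and $J\not\equiv0$ on $V$. Every form of degree at most $\kappa^{i+1}m$ vanishing on $Z$ vanishes on $V$, so $J\not\equiv0$ on $Z$. Thus a dense open subset of $Z$ lies in $S^\circ$, which has dimension $\dim V-r$. Hence $\delta_0\geq\dim V\geq k+r$.
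\end{proof}

\section{A Lefschetz theorem for frames}\label{sec:lef}

Any finite collection of data over $K$ spreads out over a smooth complex variety $T$ with $\overline{\C(T)}=K$. For very general $t\in T$, there is a field isomorphism $K\cong\C$ which identifies the data with their fibre at $t$ (cf.\ \cite[Lemma 2.1]{Via13}). Topological statements refer to such an identification.

The next proof uses two classical ideas. The lower bound for the differential is a form of Teissier's idealistic Bertini theorem \cite{Tei77}, and the perturbation by $J^2$ is modelled on Tougeron's implicit function theorem \cite{Tou72}.

\begin{proposition}\label{prop:lef}
Fix a frame. Let $V'$ be a connected component of $V^\circ$ which meets $X$, and suppose that $S'=V'\cap X$ has dimension $e\geq1$. Then $S'$ is connected, and the pair $(V',S')$ is $e$-connected.
\end{proposition}

\begin{proof}
Put $\cN=\O_Y(m)^c\oplus E$ and $\Phi=(G,s)\in H^0(\cN)$. Spread out the frame over $T$, and let $\mathcal S^\circ\subseteq Y\times T$ be the resulting family of the varieties $S^\circ$. Choose a resolution $\widetilde{\mathcal S}$ of its closure. After shrinking $T$, the resolution is an isomorphism over $\mathcal S^\circ$, the derivations $\partial/\partial t_\alpha$ are regular on $T$, and $\widetilde{\mathcal S}\to T$ is smooth and proper. Fix a very general $t\in T$, Hermitian metrics, and a smooth connection $\nabla$ on $\cN$. In this proof, $A$ denotes constants which may depend on all of these data.

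\emph{Step 1: the differential of $\Phi$.} We claim that for $x\in S'$, the map $\nabla\Phi:T_xY\to\cN_x$ has a right inverse of norm at most $A/|J(x)|$.

Consider first the total differential $T_xY\oplus T_tT\to\cN_x$. Since $\Theta$ is bounded, there are unit vectors $\theta_1,\dots,\theta_c\in\cT_x$ with $|\det(\theta_iG_b)|\geq|J(x)|/A$. These vectors kill $s$ at $x$. The evaluation map $B\to E_x$ has a right inverse bounded independently of $x$. The resulting block triangular matrix shows that the total differential has a right inverse of norm at most $A/|J(x)|$.

The fibre $\widetilde{\mathcal S}_t$ is compact, and $\widetilde{\mathcal S}\to T$ is a submersion. So for each $v\in T_tT$ and $x\in S'$ there is $w\in T_xY$ such that $|w|\le A|v|$ and $(w,v)$ is tangent to $\mathcal S^\circ$. The total differential then takes the same value on $(w',v)$ and on $(w'-w,0)$ for any $w'$. The claim follows.

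\emph{Step 2: a general perturbation.} By the definition of a frame, there is a map $\bigoplus_i\O_Y(d_i-a)^{r_i}\to E$ which is an isomorphism where $J\neq0$. On this open set we write $s=(f_1,\dots,f_r)$. Let $\sigma=(\sigma_1,\dots,\sigma_r)$ be a section of $\bigoplus_i\O_Y(d_i-a-2j)^{r_i}$, and put
\[ S'_\sigma=V'\cap\{s+J^2\sigma=0\}. \]
Since $d_i-a-2j\geq1$, each linear system spanned by $f_l$ and the forms $J^2\sigma_l$ embeds $V'$ in a projective space. Apply the Lefschetz theorem for general hyperplane sections of smooth quasi-projective varieties \cite[Part II, \S1.2]{GM88} $r$ times. For general $\sigma$, it shows that $S'_\sigma$ is smooth and connected, and that $(V',S'_\sigma)$ is $e$-connected. We may take $\|\sigma\|$ as small as we like.

\emph{Step 3: an isotopy.} For $u\in[0,1]$ put $\Phi_u=\Phi+u(0,J^2\sigma)$. Let $x_0\in S'$ and $\lambda=|J(x_0)|$. The function $|J|$ and the least singular value of $\nabla\Phi$ are Lipschitz on $Y$, and $|\nabla(J^2\sigma)|\le A\|\sigma\|\,|J|$. By Step 1, there is therefore $\rho>0$, independent of $x_0$, with the following property. If $\|\sigma\|\le\rho$, then on the ball of radius $\rho\lambda$ about $x_0$ we have
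\[ \lambda/2\le|J|\le2\lambda,\qquad\|(\nabla\Phi_u)^+\|\le A/\lambda . \]
Here $\nabla\Phi_u$ is surjective and $(\nabla\Phi_u)^+$ is its right inverse with image orthogonal to the kernel. Consider the differential equation
\[ \dot x=-(\nabla\Phi_u)^+(0,J^2\sigma),\qquad x(0)=x_0 . \]
On the ball, the speed is at most $A\|\sigma\|\lambda$. So if $\|\sigma\|$ is small, independently of $x_0$, the solution exists for $u\in[0,1]$ and stays in the ball.

Along any solution of this equation, $\Phi_u(x(u))$ has zero covariant derivative. The time-one flow therefore restricts to an open embedding $\psi:S'\to S'_\sigma$, which is homotopic in $V'$ to the inclusion of $S'$. The map $\psi$ is proper, because $|J\circ\psi|\le2|J|$. As $S'_\sigma$ is connected, $\psi$ is a homeomorphism, and the result follows from Step 2.
\end{proof}

We pass from topology to line bundles by the following standard argument.

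\begin{lemma}\label{lem:pic}
Let $U'\subseteq U$ be smooth connected quasi-projective complex varieties such that $(U,U')$ is $2$-connected. If $L\in\Pic(U')$ and $c_1(L)$ lies in the image of $H^2(U,\C)$, then $L$ lies in the image of $\Pic(U)$.
\end{lemma}

\begin{proof}
Choose smooth projective compactifications with a morphism $\overline{U'}\to\overline U$. By strictness \cite{Del71}, the rational class $c_1(L)$ comes from $W_2H^2(U,\Q)$, and hence from $H^2(\overline U,\Q)$. By semisimplicity it comes from a Hodge class, hence from a rational divisor class. So for some $b\geq1$ and $L_1\in\Pic(U)$, the bundle $L^b\otimes L_1^{-1}$ on $U'$ has zero rational Chern class.

The kernel of $H^2(\overline{U'},\Q)\to H^2(U',\Q)$ is spanned by boundary divisors. So a power of this bundle is the restriction of an element of $\Pic^0(\overline{U'})$. The map $\Pic^0(\overline U)\to\Pic^0(\overline{U'})$ is onto, because $W_1H^1(U,\Q)\cong W_1H^1(U',\Q)$. After changing $b$ and $L_1$, we may therefore assume $L^b=L_1|_{U'}$.

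Now use the Kummer sequence. Restriction from $U$ to $U'$ is injective on $H^2(-,\mu_b)$, so $L_1=L_2^b$ for some $L_2\in\Pic(U)$. It is bijective on $H^1(-,\mu_b)$, so the $b$-torsion bundle $L\otimes L_2^{-1}$ also extends to $U$.
\end{proof}

\section{Connections with poles of low degree}\label{sec:NL}

Fix a frame with $c=\nu-r-2$, and assume that the scheme $S=X\cap\{G=0\}$ has dimension $2$. It is the zero scheme of a regular section of $\cN=\O_Y(m)^c\oplus E$. So it is Gorenstein of pure dimension $2$, though it may be reducible or nonreduced. This section proves the following.

\begin{proposition}\label{prop:NL}
Let $Z\subseteq S$ be an integral curve not contained in $\{J=0\}$. Then the class of $\wh Z\cap\wh S^\circ$ in $H^2_{\rm dR}(\wh S^\circ/K)$ lies in the image of $H^2_{\rm dR}(\wh V^\circ/K)$.
\end{proposition}

\subsection{Vanishing}

\begin{lemma}\label{lem:coh}
Let $j\le\ell\le5j$.
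\begin{enumerate}[\normalfont(i)]
\item $H^1(S,\hO^1_X(\ell)|_S)=0$.
\item Every section of $\hO^2_X(\ell)|_S$ is the image of a section of $\hO^2_Y(\ell)$ on $Y$.
\item A section of $\hO^3_Y(\ell)$ with zero image in $\hO^3_X(\ell)|_S$ lies in $\sum_bG_b\cdot H^0(\hO^3_Y(\ell-m))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA=\Sym^uE^\vee\otimes\hO_Y^p(\ell)$ with $u+p\le3$. Each $\bigwedge^i\cN^\vee\otimes\cA$ is a direct sum of twists of bundles from a fixed finite list. The twist is at least $\ell-cm\geq a$ if no factor $E^\vee$ occurs, and at most $\ell-d\le-a$ otherwise. By (c), these bundles have no cohomology in degrees $1,\dots,\nu-1$. The Koszul resolution of $\O_S$ has length $\nu-2$, so
\begin{equation}\label{eq:acm}
H^1(S,\cA|_S)=0,\qquad H^0(S,\cA|_S)=\coker\big(H^0(\cN^\vee\otimes\cA)\to H^0(\cA)\big).
\end{equation}
Moreover $H^0(E^\vee\otimes\cA)=0$, and $H^0(\cA)=0$ if $u\geq1$.

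The conormal sequence $0\to E^\vee|_X\to\hO^1_Y|_X\to\hO^1_X\to0$ gives exact complexes of vector bundles on $S$,
\begin{equation}\label{eq:res}
0\to\Sym^pE^\vee\to\Sym^{p-1}E^\vee\otimes\hO^1_Y\to\dots\to\hO^p_Y\to\hO^p_X\to0 .
\end{equation}
Let $\cC_p$ be the cokernel of the first nontrivial map. We claim that
\begin{equation}\label{eq:C}
H^1(S,\cC_p(\ell))=0\qquad(1\le p\le3).
\end{equation}
By \eqref{eq:acm}, it suffices to show that this map, twisted by $\O(\ell)$, is injective on $H^2$. Put $L=\omega_Y\otimes\det\cN\otimes\O_Y(-\ell)$, so that $L|_S=\omega_S(-\ell)$. By Serre duality and the identity $D_gs=g$, it suffices to show that the multiplication map
\[ B\otimes H^0(S,\Sym^{p-1}E\otimes L)\longrightarrow H^0(S,\Sym^pE\otimes L) \]
is onto. All twists occurring in
\[ \textstyle\bigwedge^i\cN^\vee\otimes\Sym^pE\otimes L\ =\ \bigwedge^{\nu-2-i}\cN\otimes\Sym^pE\otimes\omega_Y(-\ell) \]
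are at least $d-\ell\geq a$. Hence every section of $\Sym^pE\otimes L$ on $S$ extends to $Y$. On $Y$ the multiplication map is onto by (c), since $\Sym^pE$ is a summand of $E\otimes\Sym^{p-1}E$. This proves \eqref{eq:C}.

For $p=1$, \eqref{eq:C} is (i). For $p=2$, the kernel of $\hO^2_Y|_S\to\hO^2_X|_S$ is $\cC_2$, so (ii) follows from \eqref{eq:C} and \eqref{eq:acm}. For $p=3$, the kernel of $\hO^3_Y|_S\to\hO^3_X|_S$ is $(E^\vee\otimes\hO_Y^2)|_S/\cC_3$. Its twist by $\O(\ell)$ has no sections, again by \eqref{eq:C} and \eqref{eq:acm}. So a section as in (iii) vanishes in $\hO^3_Y(\ell)|_S$, and \eqref{eq:acm} gives the result.
\end{proof}

\subsection{The connection and its curvature}

For a $p$-form $\gamma$ on $\wh Y$, put
\[ \Pi(\gamma)=\iota_\Theta(dG\wedge\gamma). \]
The operator $\Pi$ is $\O$-linear and raises degrees by $j$. It kills multiples of the $dG_b$, and
\begin{equation}\label{eq:Pi}
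\Pi(\gamma)\equiv J\gamma\pmod{dG_1,\dots,dG_c}.
\end{equation}
Since $\Theta$ is tangent to $\wh X$, the operator induces a map $\Pi:\hO^p_S\to\hO^p_X(j)|_S$. Its composite with the projection to $\hO_S^p(j)$ is multiplication by $J$.

The point of the next lemma is that the order of the pole along $\{J=0\}$ does not depend on $Z$.

\begin{lemma}\label{lem:conn}
There is a section $\eta$ of $\hO^1_S(j)$ over $S\setminus Z$ such that $\eta/J-df/f$ is regular whenever $f$ is a local equation of $Z$ on $S^\circ$.
\end{lemma}

\begin{proof}
We first construct the polar part along $Z$. Let $\pi:\widetilde Z\to Z$ be the normalization. The top exterior power of the generically surjective map $\pi^*\hO^1_X\to\hO^1_{\widetilde Z}$, whose kernel has rank $c+1$, is a regular section of
\[ \pi^*\hO_X^{c+1}\otimes\omega_{\widetilde Z}\otimes\pi^*\omega_X^{-1}. \]
Since $\pi_*\omega_{\widetilde Z}\subseteq\omega_Z$, we obtain a section $\tau$ of $\hO^{c+1}_X\otimes\omega_Z\otimes\omega_X^{-1}$; this is the fundamental class of $Z$. At the generic point of $Z$, adjunction identifies $\omega_Z\otimes\omega_X^{-1}$ with the determinant of the normal bundle. After fixing a sign, $\tau$ is there the tautological element $(dG\wedge df)\otimes(dG\wedge df)^\vee$.

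As $S$ is Gorenstein with $\omega_S=\omega_X(cm)|_S$, there is an exact sequence
\[ 0\longrightarrow\O_S\longrightarrow\mathcal{H}om(I_{Z/S},\O_S)\longrightarrow\omega_Z\otimes\omega_S^{-1}\longrightarrow0, \]
and $\iota_\Theta\tau$ is a section of $\hO^1_X(j)\otimes\omega_Z\otimes\omega_S^{-1}$. It equals the polar part of $\Pi(df)/f$ at the generic point of $Z$. Since $\omega_Z$ is torsion free, the same is true everywhere on $S^\circ$. By Lemma~\ref{lem:coh}(i), $\iota_\Theta\tau$ lifts to a global section of $\hO^1_X(j)\otimes\mathcal{H}om(I_{Z/S},\O_S)$. Let $\eta$ be the image of this section in $\hO^1_S(j)$ over $S\setminus Z$. By \eqref{eq:Pi}, the polar part of $\eta$ on $S^\circ$ is that of $J\,df/f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:NL}]
By Lemma~\ref{lem:conn}, the form $\eta/J$ defines a regular connection on the line bundle $\O(\wh Z)$ over $\wh S^\circ$. Its curvature $\beta=d(\eta/J)$ is a regular $2$-form on $\wh S^\circ$, which represents the class of $\wh Z$ up to sign. It suffices to extend $\beta$ to a closed form on $\wh V^\circ$.

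Define a section $\gamma$ of $\hO^2_X(3j)|_S$ by
\[ \gamma=\Pi(J^2\beta)\ \text{ on }S^\circ,\qquad\gamma=\Pi(J\,d\eta-dJ\wedge\eta)\ \text{ on }S\setminus Z. \]
The two definitions agree on the overlap. They cover all of $S$ except the finite set $Z\cap\{J=0\}$. Since $S$ is Cohen--Macaulay of dimension $2$, the section extends to $S$. By Lemma~\ref{lem:coh}(ii), it is the image of some $\widetilde\gamma\in H^0(Y,\hO^2_Y(3j))$. By \eqref{eq:Pi}, the form $\widetilde\gamma/J^3$ restricts to $\beta$ on $\wh S^\circ$.

It remains to see that this form is closed on $\wh V^\circ$. We have $d(\widetilde\gamma/J^3)=\xi/J^4$, where
\[ \xi=J\,d\widetilde\gamma-3\,dJ\wedge\widetilde\gamma\ \in\ H^0(Y,\hO_Y^3(4j)). \]
Over $S\setminus Z$, the image of $\widetilde\gamma$ in $\hO_S^2(3j)$ is $J^2d\eta-J\,dJ\wedge\eta$. So the image of $\xi$ in $\hO^3_S(4j)$ is
\[ J\cdot3J\,dJ\wedge d\eta-3J^2\,dJ\wedge d\eta=0 . \]
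Hence $\Pi(\xi)$ has zero image in $\hO^3_X(5j)|_S$ over $S\setminus Z$. The same holds over $S$, because $S$ has no embedded components. By Lemma~\ref{lem:coh}(iii), $\Pi(\xi)$ vanishes along $\{G=0\}$. By \eqref{eq:Pi}, $J\xi$ therefore restricts to zero on $\wh V^\circ$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

It is enough to prove Theorem~\ref{A}, Theorem~\ref{B} and the first assertion of Theorem~\ref{C} in Situation~\ref{sit}. For Theorem~\ref{B}, this is because a very general $X\subseteq Y$ is obtained from the geometric generic one by a field isomorphism.

For the other two statements, the pairs $(s,Z)$ with $\deg Z$ bounded form a scheme of finite type over $B$. Consider an irreducible locally closed subset which dominates $B$. Its geometric generic point is defined over a field $K$ as in Situation~\ref{sit}. A cycle $W$ together with a rational equivalence, or a variety $V$, spreads out over a generically finite cover. So the conclusion holds on a dense open subset. By noetherian induction, it holds for all pairs lying over a dense open subset of $B$.

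\subsection{Proof of Theorem~\ref{B}}

We first combine the results of the last two sections.

\begin{lemma}\label{lem:open}
Fix a frame and $k\geq1$. Let $V'$ be a connected component of $V^\circ$ of dimension at most $k+r+1$. If $k=1$ and $\dim V'=r+2$, assume also that $\dim(X\cap\{G=0\})\le2$. Then $\CH_{k+r}(V')\to\CH_k(V'\cap X)$ is surjective.
\end{lemma}

\begin{proof}
We may assume that $S'=V'\cap X$ is nonempty of dimension $k$ or $k+1$. It is smooth, and connected by Proposition~\ref{prop:lef}. If its dimension is $k$, then $\CH_k(S')$ is generated by the image of $[V']$.

If its dimension is $k+1$, we must show that $\Pic(V')\to\Pic(S')$ is onto. Passing to the punctured cones divides both groups by the class of $\O(1)$, and the pair $(\wh V',\wh S')$ is again $(k+1)$-connected. By Lemma~\ref{lem:pic}, it suffices to show that the class of each prime divisor of $S'$ lies in the image of $H^2(\wh V',\C)$. For $k\geq2$, restriction is bijective on $H^2$. For $k=1$, this is Proposition~\ref{prop:NL}.
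\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Call a closed subset of $\Sigma$ \emph{good} if the class of every $k$-dimensional subvariety of $X$ contained in it lies in the image of $\CH_{k+r}(\Sigma)\to\CH_k(\Sigma\cap X)$. Finite sets are good, as are finite unions and closed subsets of good sets. We prove the following by induction on $\delta\le\dim\Sigma$.

\begin{itemize}
\item[$(\ast_\delta)$] Let $\Sigma'\subseteq\Sigma$ be defined in degree $m_0$, where $6\kappa^{\nu+\delta}m_0\le d$. If every component of $\Sigma'$ of dimension greater than $\delta$ is good, then $\Sigma'$ is good.
\end{itemize}

The case $\delta=\dim\Sigma$ gives the theorem with $\epsilon=1/(6\kappa^{2\nu})$, and $(\ast_0)$ is clear. Let $\delta\geq1$. By $(\ast_{\delta-1})$, it suffices to show that the $\delta$-dimensional components of $\Sigma'$ are good. Suppose that some are not. Write $\Sigma'=\Zer(\fa)$ with $\fa$ generated in degree $m_0$. Among the $\delta$-dimensional components which are not good, let $V_1,\dots,V_u$ be those of smallest threshold. Apply Proposition~\ref{prop:frames} to them.

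Put $\Sigma''=\Sigma^\flat\cap\{J=0\}$. This set is defined in degree $\kappa m_0$. It contains no $V_i$, and no component of $\Sigma'$ of larger threshold. So all its components of dimension at least $\delta$ are good. By $(\ast_{\delta-1})$, the set $\Sigma''$ is good.

Now apply Lemma~\ref{lem:open} to $V'=V_1\setminus\{J=0\}$. Its extra hypothesis holds when $k=1$: the set $\{G=0\}$ is defined in degree $\kappa m_0$ and has dimension at most $\dim\Sigma\le r+2$, so by Proposition~\ref{prop:proper} it contains no threefold lying on $X$.

Let $Z\subseteq V_1\cap X$ have dimension $k$. By the lemma, there is a $(k+r)$-cycle $W$ on $V_1$ whose Gysin image agrees with $[Z]$ on $V'\cap X$. By the localization sequence, the difference comes from $\CH_k(V_1\cap X\cap\{J=0\})$. This set lies in the good set $\Sigma''$. Hence $V_1$ is good, a contradiction.
\end{proof}

\subsection{Hilbert functions}

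Write $h_V$ for the Hilbert function of a subvariety $V\subseteq\P^N$ of dimension $\delta\le \nu$. We use the estimates
\begin{equation}\label{eq:hilb}
\binom{m+\delta}{\delta}\le h_V(m)\le\deg V\cdot\binom{m+\delta}{\delta},\qquad h_V(m')\geq A^{-1}\Big(\frac{m'}m\Big)^\delta h_V(m)\quad(m'\geq m\geq1),
\end{equation}
where $A$ denotes a constant. The first inequality follows by projecting onto $\P^\delta$, and the second is due to Chardin \cite{Cha89}. For the third, re-embed $V$ by forms of degree $m$ as a nondegenerate subvariety of $\P^{h-1}$, where $h=h_V(m)$. A general zero-dimensional linear section spans a $\P^{h-1-\delta}$. Summing over successive hyperplane sections gives
\[ h_V(bm)\geq(h-\delta)\binom{b+\delta-1}{\delta}. \]
Now take $b=\lfloor m'/m\rfloor$ and note that $h-\delta\geq h/(\delta+1)$.

Put $\Delta=d_1^{r_1}\cdots d_q^{r_q}$. For large $d$, the ratio $\deg X/\Delta$ is close to $\deg Y$. Put $\epsilon_0=1/(6\kappa^{2\nu})$ and $m_i=\lfloor\epsilon_0d_i\rfloor$. The next proof follows the growth of $h_Z$ through successive ranges of degrees, in the spirit of \cite{CP99}.

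\begin{lemma}\label{lem:hilb}
Every subvariety $Z\subseteq X$ of dimension $k\geq1$ satisfies
\[ h_Z(m_1)\ \le\ A\,m_1^{k+r}\,\frac{\deg Z}{\Delta}. \]
\end{lemma}

\begin{proof}
Let $\rho_i=r_i+\dots+r_q$. The variety $Z$ lies on the zero locus of the generic section of $\bigoplus_{l\geq i}E_l(d_l)$. Proposition~\ref{prop:proper} applies to this zero locus, with $d_i$ in place of $d$ and the same constants. It gives a variety $V_i$ of dimension at least $k+\rho_i$ with $Z\subseteq V_i\subseteq\Sigma_{m_i}(Z)$. Thus $h_{V_i}$ and $h_Z$ agree in degrees at most $m_i$. By \eqref{eq:hilb},
\[ h_Z(m_i)\geq A^{-1}(m_i/m_{i-1})^{k+\rho_i}\,h_Z(m_{i-1})\qquad(2\le i\le q). \]
Multiplying these inequalities gives
\[ h_Z(m_q)\ \geq\ A^{-1}\,h_Z(m_1)\,m_1^{-k-r}\,m_q^k\prod_im_i^{r_i}. \]
Finally $h_Z(m_q)\le A\,m_q^k\deg Z$, again by \eqref{eq:hilb}.
\end{proof}

\subsection{Proofs of Theorems~\ref{A} and~\ref{C}}

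\begin{proof}[Proof of Theorem~\ref{A}]
Let $\Sigma=\Sigma_{m_1}(Z)$. Every component $V$ of $\Sigma$ satisfies $h_V(m_1)\le h_Z(m_1)$. If $\deg Z\le\epsilon d^2\deg X$ with $\epsilon$ small, then Lemma~\ref{lem:hilb} gives
\[ h_Z(m_1)<\binom{m_1+k+r+2}{k+r+2}. \]
So $\dim\Sigma\le k+r+1$ by \eqref{eq:hilb}. Apply Theorem~\ref{B} to $\Sigma$, and push forward to $Y$ and $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
If $\deg Z\le\epsilon d\deg X$ with $\epsilon$ small, then Lemma~\ref{lem:hilb} gives
\begin{equation}\label{eq:small}
h_Z(m_1)<\binom{m_1+k+r+1}{k+r+1}.
\end{equation}
By \eqref{eq:hilb} and Proposition~\ref{prop:proper}, $\Sigma_{m_1}(Z)$ has a component $V\supseteq Z$ of dimension exactly $k+r$. Moreover $\deg V\le m_1$. Otherwise a general projection of $V$ to $\P^{k+r+1}$ would lie on no hypersurface of degree $m_1$, contradicting \eqref{eq:small}. Hence $V$ itself is defined in degree $m_1$.

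Take a frame for $V$ as in Proposition~\ref{prop:frames}. The set $V\cap\{J=0\}$ is defined in degree $\kappa m_1$ and has dimension less than $k+r$. By Proposition~\ref{prop:proper}, it contains no component of $V\cap X$, since these have dimension at least $k$. The rest of $V\cap X$ is a transverse intersection, and it is connected by Proposition~\ref{prop:lef}. So $Z=V\cap X$, and this intersection is generically transverse.

We turn to curves on a general complex $X$. Let $\alpha$ and $\alpha'$ be the two minima in the statement. Linear sections of $Y$ show that $\alpha\le\alpha'\le A\Delta$. So for large $d$, every curve on $X$ of degree at most $\alpha'$ has the form $X\cap V$ with $\deg V\le m_1$, and its degree is $c_r(E)\cdot H\cdot V$. In particular every curve has degree at least $\alpha$. Conversely, a general $X$ meets a fixed minimizing $V$ in a curve of degree $\alpha$. Lemma~\ref{lem:hilb} and Proposition~\ref{prop:proper} give $\alpha\geq \Delta/A$.

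The subvarieties of degree at most $m_1$ which belong to no covering family of $Y$ lie in a proper closed subset. This subset contains no component of a general $X$. Hence the covering degree is at least $\alpha'$. Finally, take a covering family of subvarieties $V$ which attains $\alpha'$. Since $E$ is globally generated, the triples $(s,V,x)$ with $x\in V$ and $s(x)=0$ form an irreducible variety. It dominates both the space of pairs $(s,V)$ and the universal zero locus. So a general point of a general $X$ lies on a curve $X\cap V$ of degree $\alpha'$.
\end{proof}

\section{Complements and open questions}\label{sec:compl}

\subsection{Optimality}

The degree of the equations in Theorem~\ref{B} cannot be raised to $d$.

\begin{example}\label{ex:sharp}
Let $X=\{F=0\}\subseteq\P^4$ be smooth of degree $d\geq2$. For general forms $P$ and $Q$ of degrees $1$ and $d-1$, the hypersurface $\Sigma=\{F+PQ=0\}$ is smooth. So $\CH_2(\Sigma)$ is generated by a hyperplane section, whose image in $\CH_1(\Sigma\cap X)$ has degree $d^2$. But $\Sigma\cap X$ contains the surface $X\cap\{P=0\}$, and hence curves of degree $d$.
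\end{example}

This also marks the limit of our proof of Theorem~\ref{A}. A curve on $X\subseteq\P^4$ of degree $d^3$ need not lie on any hypersurface of degree less than $d$. The exponent in Theorem~\ref{A} therefore cannot be improved through Theorem~\ref{B} alone.

\subsection{Larger degrees}

The first case of the conjecture of Griffiths and Harris beyond our range is the following.

\begin{question}
Fix $b>0$, and let $X\subseteq\P^4$ be a general hypersurface of degree $d\gg b$. Is every curve on $X$ of degree at most $bd^3$ rationally equivalent to a multiple of a plane section?
\end{question}

\end{document}
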